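# KAM for the high-dimensional nonlinear quantum harmonic oscillator at arbitrary coupling and without external parameters

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider the nonlinear Schrödinger equation with harmonic potential on $\mathbb R^d$, with no multiplier or other external parameter. For every $d\ge2$, every integer power $p\ge1$ and every defocusing coupling constant outside a countable set, however large, the ground state is surrounded by linearly stable invariant tori of every finite dimension. The tori need not be radial, and linear stability holds in the full phase space. The proof combines a KAM theorem for multiple normal frequencies with the arithmetic of the excitation spectrum in the Thomas–Fermi limit.

## 1 Introduction

This paper concerns quasi-periodic solutions of
$$\mathrm iu_t+Tu+\varepsilon|u|^{2p}u=0,\qquad T=-\Delta+|x|^2,\quad x\in\mathbb R^d,\quad d\ge2,\tag{1.1}$$
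where $p\ge1$ is an integer. This is the system $\dot u=\mathrm i\,\partial H/\partial\bar u$ with
$$H=(Tu,u)+\frac{\varepsilon}{p+1}\int|u|^{2p+2}dx .$$
Liu, Qi and Shi [15] constructed linearly stable tori under two restrictions: a Hermite multiplier $M_\rho$ is added to $T$ to supply parameters, and $\varepsilon$ is small. We remove both restrictions, for all $d$ and $p$. The price is an explicit condition on the tangential sites.

KAM theory for PDEs goes back to Kuksin [12] and Wayne [21]. Kuksin and Pöschel [13] replaced external parameters by amplitudes. On $\mathbb T^d$, Schrödinger equations with parameters were treated by Bourgain [3] and by Eliasson and Kuksin [4]. For completely resonant equations on tori see [2, 7, 17, 20]. For the harmonic oscillator, Grébert and Thomann [10] treated $d=1$ with a typical additional potential, and noted that the zero potential was out of their reach. Grébert and Paturel [8, 9] showed how to handle clusters of unbounded size, and [15] builds on their work.

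Without the multiplier, all linear frequencies of (1.1) are integers. We therefore expand around the nonlinear ground state instead of zero, as Faou, Gauckler and Lubich [5] did around plane waves. The new frequencies are not explicit, but they are analytic in $\varepsilon$. As in degenerate KAM theory [1], it is then enough to understand the resonances that hold identically.

We find these by comparing $\varepsilon=0$ with $\varepsilon=\infty$. At infinity the frequencies converge to square roots of integers. This limit was derived formally by Stringari [18]; see also [6, 11]. We prove the version that we need. The twist determinant is meromorphic in $\varepsilon$, and we show that it is nonzero near $\varepsilon=0$.

The twist is small, and some low order divisors vanish by symmetry, so the KAM theorem of [15] does not apply. We prove one that allows both features. It also asks less of the Hessian. We use the norm $\sup(ij)^\beta\|A_i^j\|$, a block version of the norm of [10]. It has no off-diagonal weight, and $\beta$ stays fixed during the iteration.

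Section 2 states the results. Sections 3–6 prove the KAM theorem. Section 7 studies the linearization at the ground state, and Section 8 its resonances. Section 9 constructs the tori. Section 10 shows that most choices of sites are admissible. The Appendix contains two lemmas on Hermite functions.

## 2 Main results

### 2.1 An abstract KAM theorem

Let $\mathfrak L=\{(j,\iota):j\ge1,\ 1\le\iota\le d_j\}$ with $d_j\le c^*j^{d^*}$. The indices with a given $j$ form a *block*. Write $\zeta=(z,\bar z)$ with $z\in\mathbb C^{\mathfrak L}$, and treat $z,\bar z$ as independent variables. A function is *real* if it is real when $\theta,r$ are real and $\bar z$ is the conjugate of $z$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear.

Fix $s\ge\frac12$ and $0<\beta\le\frac12$. The space $Y_s$ has norm $\|\zeta\|_s^2=\sum_jj^{2s}|\zeta_j|^2$. For a block matrix put
$$|A|_\beta=\sup_{i,j}\,(ij)^\beta\|A_i^j\|,$$
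with the operator norm on blocks. For $0<\sigma,\mu\le1$ let
$$\mathcal O(\sigma,\mu)=\{(\theta,r,\zeta)\in(\mathbb C/2\pi\mathbb Z)^n\times\mathbb C^n\times Y_s:\ |\Im\theta|_\infty<\sigma,\ |r|_\infty<\mu^2,\ \|\zeta\|_s<\mu\}.$$
For $f$ holomorphic on this set, define
$$[f]_{\sigma,\mu}=\sup_{\mathcal O(\sigma,\mu)}\max\{\mu^{-2}|f|,\ \mu^{-1}\|\nabla_\zeta f\|_s,\ |\nabla^2_\zeta f|_\beta\}.$$
If $f$ depends on $\rho$ in a compact set $\mathcal D\subset\mathbb R^n$, then $[f]_{\sigma,\mu,\mathcal D}$ is the supremum plus the Lipschitz constant of $\rho\mapsto f$ in this norm. The *jet* $f^T$ is the Taylor polynomial of weight two at $r=\zeta=0$, where $r$ has weight two and $\zeta$ weight one.

The vector field $X_f$ is given by $\dot\theta=\partial_rf$, $\dot r=-\partial_\theta f$, $\dot z=\mathrm i\partial_{\bar z}f$, and $\{f,g\}=df\cdot X_g$.

Fix *charges* $\mathbf m\in\mathbb Z^n$ and $m_\alpha\in\mathbb Z$, $\alpha\in\mathfrak L$. They may all be zero. A function is *invariant* if it is unchanged by $(\theta,z_\alpha)\mapsto(\theta+t\mathbf m,e^{\mathrm itm_\alpha}z_\alpha)$. A *normal form* is an invariant function
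$$h=\langle\omega,r\rangle+\sum_j\langle Q_jz_j,\bar z_j\rangle,\qquad \omega\in\mathbb R^n,\quad Q_j\text{ Hermitian}.$$
Each $Q_j$ preserves the subspaces of given charge. We label its eigenvalues $\Lambda_\alpha$, in increasing order within each such subspace. The *divisors* of $h$ are the numbers
$$\langle k,\omega\rangle+\sum l_\alpha\Lambda_\alpha,\qquad k\in\mathbb Z^n,\quad l_\alpha\in\mathbb Z,\quad\sum|l_\alpha|\le2,\quad\langle k,\mathbf m\rangle+\sum l_\alpha m_\alpha=0 .$$
For $k=0$ we omit $l=0$ and the differences of two eigenvalues of one block.

**Theorem 2.1.** *Let $M,K\ge1$, $b_1>0$, $b_0\in\mathbb R$ and $0<\gamma\le1$. Let $h$ be a normal form such that, for $\rho,\rho'\in\mathcal D$:*

**(A1)** *$|\omega|\le M$ and $\gamma|\rho-\rho'|\le|\omega(\rho)-\omega(\rho')|\le M|\rho-\rho'|$.*

**(A2)** *$\|Q_j-b_1j-b_0\|\le Mj^{-\beta}$ and $\|Q_j(\rho)-Q_j(\rho')\|\le\frac1{16}K\gamma|\rho-\rho'|$.*

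**(A3)** *Every divisor with $|k|<K$ has modulus at least $\gamma$.*

*There are $\tau_*=\tau_*(n,d^*,\beta)\ge1$ and $\epsilon_*>0$, independent of $\gamma$ and $\mu$, with the following property. If $f$ is real and invariant and $[f]_{\sigma,\mu,\mathcal D}\le\epsilon\le\epsilon_*\gamma^{\tau_*}$, then there exist:*

*(1) a compact set $\mathcal D_*\subset\mathcal D$ with $\operatorname{meas}(\mathcal D\setminus\mathcal D_*)\le\epsilon^{1/\tau_*}$;*

*(2) for each $\rho\in\mathcal D_*$, a real analytic symplectic embedding $\Phi:\mathcal O(\sigma/2,\mu/2)\to\mathcal O(\sigma,\mu)$, moving $(\theta,\mu^{-2}r,\mu^{-1}\zeta)$ by at most $\epsilon^{1/2}$, such that*
$$(h+f)\circ\Phi=\mathrm{const}+h_*+f_*,\qquad f_*^T=0.\tag{2.1}$$
*Here $h_*$ is a normal form, and the supremum and Lipschitz constant of $\omega_*-\omega$ are at most $\epsilon^{1/2}$.*

In the coordinates (2.1), the torus $r=\zeta=0$ is invariant. Its normal linearized flow $\dot z_j=\mathrm iQ_{*j}z_j$ is an isometry of $Y_s$. We call a torus *linearly stable* if it admits such coordinates.

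**Remark 2.1.** For $s\ge2\beta$, the Hessian norm $|A|_{s,\beta}$ of [15] controls $|A|_{\beta/2}$. Indeed, its off-diagonal weight is at least $c\max(i,j)^{s/2}$ when $i/j\notin[\frac12,2]$.

### 2.2 Application to the oscillator without external parameters

Let $\mathcal H^s=D(T^s)$. We use the orthonormal basis
$$\Psi_\alpha=\mathrm{const}\cdot L_q^{(\ell+d/2-1)}(|x|^2)\,Y(x)\,e^{-|x|^2/2},\qquad T\Psi_\alpha=(2\nu_\alpha+d)\Psi_\alpha,\quad\nu_\alpha=2q+\ell .$$
Here $L_q^{(\cdot)}$ is a Laguerre polynomial. The factor $Y$ runs through an orthogonal basis of homogeneous harmonic polynomials of degree $\ell$ with $-\mathrm i(x_1\partial_2-x_2\partial_1)Y=m_\alpha Y$. We call $\nu_\alpha$ the *level*.

One has $|m_\alpha|\le\ell$, and $m_\alpha=\ell$ only for $Y=(x_1+\mathrm ix_2)^\ell$. We call this last mode the *site* $(q,\ell)$. The Gaussian has index $0$. Put
$$\mathcal N_\alpha=2q+\ell+pq(2q+2\ell+d-2),\qquad g_{\alpha\alpha'}=\int\Psi_0^{2p-2}|\Psi_\alpha\Psi_{\alpha'}|^2dx .$$

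Given sites $\alpha_1,\dots,\alpha_n$, set $\alpha_0=0$ and shorten a subscript $\alpha_b$ to $b$. Let $C_*=C_*(d,p,n)$ be a large constant, fixed in the proof. The sites are *admissible* if:

**(S1)** The squarefree parts of $\mathcal N_1,\dots,\mathcal N_n$ are distinct and at least $C_*$.

**(S2)** If $1\le a<b\le n$, $\mathcal N_\alpha=\mathcal N_a$, $\mathcal N_{\alpha'}=\mathcal N_b$ and $\nu_\alpha+\nu_{\alpha'}=\nu_a+\nu_b$, then $\nu_\alpha=\nu_a$.

**(S3)** For $0\le a<b\le n$, we have $|\nu_a-\nu_b|\ge C_*$ and $C_*g_{ab}\le\sqrt{g_{aa}g_{bb}}$.

For $\varepsilon\ge0$, the ground state $\phi$ is the positive minimizer of $H$ on $\|u\|_{L^2}=1$. It solves $T\phi+\varepsilon\phi^{2p+1}=\lambda\phi$. This branch extends analytically to an interval $\mathcal I=(-\varepsilon_0,\infty)$ with $\varepsilon_0>0$. Section 7 defines its excitation frequencies $\Omega_\alpha$ and amplitudes $\Psi_\alpha^+,\Psi_\alpha^-$. At $\varepsilon=0$ these equal $2\nu_\alpha$, $\Psi_\alpha$ and $0$. Put
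$$\omega^0=(\lambda,\lambda+\Omega_1,\dots,\lambda+\Omega_n).$$

**Theorem 2.2.** *Let $d\ge2$, $p\ge1$ and $n\ge1$.*

*(1) Among the $n$-tuples of sites with $0\le q_b,\ell_b<L$, the proportion of admissible ones tends to $1$ as $L\to\infty$.*

*(2) There is a countable set $\mathcal E\subset\mathcal I$ with the following property. Fix $\varepsilon\in\mathcal I\setminus\mathcal E$, admissible sites, an integer $s>1+d/4$, a compact box $\mathcal D\subset\mathbb R\times(0,\infty)^n$, and $P\ge1$. For all small $\eta>0$ there is $\mathcal D_\eta\subset\mathcal D$ with*
$$\operatorname{meas}(\mathcal D\setminus\mathcal D_\eta)\le\eta^P$$
*such that each $\rho=(\rho_0,\dots,\rho_n)\in\mathcal D_\eta$ gives an analytic embedding $U:\mathbb T^{n+1}\to\mathcal H^s$ for which $U(\theta+t\omega_*)$ solves (1.1). The torus is linearly stable in the whole of $\mathcal H^s$, and*
$$U(\theta)=e^{\mathrm i(\theta_0+O(\eta))}\Big(\phi+\eta\sum_{b=1}^n\sqrt{\rho_b}\big(e^{\mathrm i(\theta_b-\theta_0)}\Psi_b^++e^{-\mathrm i(\theta_b-\theta_0)}\overline{\Psi_b^-}\big)+O(\eta^2)\Big).$$
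*The frequency vector is Diophantine, and $\omega_*=\omega^0+\eta^2\nabla Z(\rho)+O(\eta^3)$ for a nondegenerate quadratic form $Z$.*

**Remark 2.2.** Multiplying $u$ by a constant exchanges coupling and mass. So for a fixed $\varepsilon>0$, the theorem applies to the ground states of all masses outside a countable set. In particular, every defocusing ground state is a limit of linearly stable tori of each finite dimension. For $\varepsilon<0$ the theorem covers small masses.

**Remark 2.3.** The sites $(0,\ell_b)$ are admissible if the $\ell_b$ are large primes with $\ell_{b+1}\ge2\ell_b$. Here $\mathcal N_b=\nu_b=\ell_b$, and (S2) follows from $\nu_\alpha\le\mathcal N_\alpha$. Condition (S3) follows from
$$g_{ab}/\sqrt{g_{aa}g_{bb}}=(\ell_a+\ell_b)!\big/\sqrt{(2\ell_a)!\,(2\ell_b)!}\,.$$

**Remark 2.4.** With a multiplier, [15] allows any finite set of tangential modes. We do not obtain this. Our density statement is relative to the modes with $m_\alpha=\ell$.

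## 3 Matrix norm, Poisson bracket and Hamiltonian flow

In Sections 3–6, constants depend only on $n,s,\beta,c^*,d^*,b_0,b_1,M,K$ and the initial $\sigma$. Put
$$|S|_{\beta+}=\sup_{i,j}(ij)^\beta(1+|i-j|)\|S_i^j\|.$$
Define $[\cdot]^+$ like $[\cdot]$, using this norm for the Hessian.

**Lemma 3.1.** *(i) $|AS|_\beta,\,|SA|_\beta\le C|A|_\beta|S|_{\beta+}$, and $|\xi\otimes\zeta|_\beta\le\|\xi\|_s\|\zeta\|_s$.*

*(ii) If $(1+|i-j|)\|S_i^j\|\le\min\{(ij)^{-\beta},(j/i)^s\}$, then $\|S\|_{\mathcal L(Y_s)}\le C$.*

*Proof.* Hölder's inequality gives $\sup_j\sum_kk^{-2\beta}(1+|k-j|)^{-1}<\infty$. With $s\ge\beta$, this proves (i).

For (ii) we bound the scalar matrix $(i/j)^s\|S_i^j\|$ on $\ell^2$. Where $\frac12\le i/j\le2$, Schur's test applies by the sum above. Elsewhere the entries are at most $C/(i+j)$, and Hilbert's inequality applies. ∎

Apply Cauchy's estimates in $t$ to $f$, $\nabla_\zeta f$ and $\nabla_\zeta^2f$ at the point $(\theta,t^2r,t\zeta)$. This gives
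$$[f^T]_{\sigma,\mu'}\le C[f]_{\sigma,\mu}\quad(\mu'\ge\mu),\qquad[f-f^T]_{\sigma,\mu'}\le C\frac{\mu'}\mu[f]_{\sigma,\mu}\quad(\mu'\le\mu).\tag{3.1}$$

**Lemma 3.2.** *Let $0<\delta\le\sigma/4$ and $\mathcal O_a=\mathcal O(\sigma-a,(1-a)\mu)$, with norm $[\cdot]_a$. If $[S]_0^+\le\delta^2/C$, then the flow $\Phi^t$ of $S$ maps $\mathcal O_{2\delta}$ into $\mathcal O_\delta$ for $|t|\le1$, and*
$$[f\circ\Phi^t-f]_{2\delta}\le C\delta^{-2}[S]^+_0[f]_0 .$$
*The same holds for the Lipschitz norms.*

*Proof.* By scaling take $\mu=1$. We have
$$\{f,S\}=\langle\partial_\theta f,\partial_rS\rangle-\langle\partial_rf,\partial_\theta S\rangle+\langle\nabla_\zeta f,J\nabla_\zeta S\rangle,$$
where $J$ is a block diagonal isometry. Its gradient is $d(\nabla_\zeta f)X_S-d(\nabla_\zeta S)X_f$. Its Hessian is $d(\nabla^2_\zeta f)X_S-d(\nabla^2_\zeta S)X_f$, plus the matrix
$$\nabla_\zeta^2f\,J\,\nabla^2_\zeta S+\sum_b\big(\partial_{\theta_b}\nabla_\zeta f\otimes\partial_{r_b}\nabla_\zeta S-\partial_{r_b}\nabla_\zeta f\otimes\partial_{\theta_b}\nabla_\zeta S\big)$$
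and its transpose.

Each term contains at most one derivative of the triple $(f,\nabla_\zeta f,\nabla^2_\zeta f)$, and at most one of the corresponding triple for $S$. Cauchy's estimates and Lemma 3.1(i) give
$$[\{f,S\}]_{a'}\le\frac{C}{\delta(a'-a)}[f]_a[S]_0^+,\qquad\delta\le a<a'\le2\delta .$$
Using $m$ equal steps, the $m$-fold bracket has norm at most $(Cm\delta^{-2}[S]_0^+)^m[f]_0$ on $\mathcal O_{2\delta}$.

On $\mathcal O_\delta$ the field $X_S$ is bounded by $C[S]_0^+/\delta$, so the flow exists for complex $|t|\le2$. The Taylor series of $f\circ\Phi^t$ in $t$ is the Lie series, and summing it proves the claim. The bracket estimate is bilinear, so it extends to Lipschitz norms. ∎

## 4 The KAM step

In this section $h$ is a normal form with $|\omega|\le2M$ and $\|Q_j-b_1j-b_0\|\le2Mj^{-\beta}$. The Lipschitz constants of $\omega$ and $Q_j$ are at most $2M+K$. We assume that, for some $0<\kappa\le1\le N$,
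$$\text{all divisors with }|k|\le N\text{ have modulus at least }\kappa.\tag{4.1}$$

### 4.1 Homological equation

Let $\Gamma_N$ be the Fourier truncation to $|k|\le N$. The *normal part* of a jet is the $\theta$-average of its terms $1$, $r_b$ and $z_\alpha\bar z_{\alpha'}$ with $\alpha,\alpha'$ in one block.

**Lemma 4.1.** *Let $f$ be invariant and let $\hat h$ be the normal part of $f^T$. There is a unique invariant jet $S=\Gamma_NS$ with zero normal part such that*
$$\{h,S\}+\Gamma_Nf^T=\hat h .$$
*It is real if $f$ is real. For some $\tau=\tau(n,d^*,\beta)\ge n$,*
$$[\hat h]_{\sigma,\mu,\mathcal D}\le C[f]_{\sigma,\mu,\mathcal D},\qquad[S]^+_{\sigma,\mu,\mathcal D}\le C(N/\kappa)^\tau[f]_{\sigma,\mu,\mathcal D}.$$

*Proof.* The equation splits according to the Fourier index, the blocks, and the degrees in $z$ and $\bar z$. On the invariant terms of each piece, $\{\cdot,h\}=\mathrm i\mathcal L$, where $\mathcal L$ is self-adjoint for the Hilbert–Schmidt norm. Outside the normal part its eigenvalues are divisors. This gives existence, uniqueness and reality. It also gives $\|\mathcal L^{-1}\|\le1/\kappa$ on terms of degree at most one in $\zeta$.

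For quadratic terms in the blocks $(i,j)$ we need the operator norm on blocks. We argue in the spirit of [9]. Put
$$\Delta=\langle k,\omega\rangle\pm(b_1i+b_0)\pm(b_1j+b_0),\qquad e=4M\min(i,j)^{-\beta}.$$
Then $\|\mathcal L-\Delta\|\le e$ and $1+|i-j|\le C(N+|\Delta|)$. There are two cases.

- If $|\Delta|\ge2e$, then $|\Delta|\ge2\kappa/3$, and a Neumann series gives $\|\mathcal L^{-1}\|\le2/|\Delta|$.
- If $|\Delta|<2e$, then $\kappa\le3e$, so $\min(i,j)\le C\kappa^{-1/\beta}$. Passing through the Hilbert–Schmidt norm gives $\|\mathcal L^{-1}\|\le\kappa^{-1}d_{\min(i,j)}^{1/2}$.

In both cases
$$(1+|i-j|)\|\mathcal L^{-1}\|\le CN\kappa^{-1-d^*/(2\beta)}.$$

Let $F$ be the $k$-th Fourier coefficient of $\nabla_\zeta^2f^T$. By Cauchy's estimate it is bounded on $Y_s$, so
$$\|F_i^j\|\le e^{-\sigma|k|_1}[f]_{\sigma,\mu}\min\{(ij)^{-\beta},(j/i)^s\}.$$
Thus $\mathcal L^{-1}F$ is bounded in $|\cdot|_{\beta+}$, and also in $\mathcal L(Y_s)$ by Lemma 3.1(ii). For differences in $\rho$, use the resolvent identity and the fact that $\mathcal L$ has Lipschitz constant at most $CN$. Summing over $|k|\le N$ gives the bound for $S$. The bound for $\hat h$ follows from the bound for $F_j^j$. ∎

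### 4.2 New Hamiltonian

Put $g=\hat h-\Gamma_Nf^T$. Then $(h+f)\circ\Phi^1=h+\hat h+f_+$, where
$$f_+=(f-\Gamma_Nf^T)+(f\circ\Phi^1-f)+\int_0^1(g\circ\Phi^t-g)\,dt .$$
Suppose that $[f]_{\sigma,\mu,\mathcal D}\le\epsilon$, that $C(N/\kappa)^\tau\epsilon\le\delta^2$, and that $\mu_+\le\mu/2$. Restricting to the radius $\mu_+$ multiplies a norm by at most $(\mu/\mu_+)^2$. Hence (3.1) and Lemmas 3.2 and 4.1 give
$$[f_+]_{\sigma-2\delta,\mu_+,\mathcal D}\le C\epsilon\Big(\frac{\mu_+}\mu+\frac{\mu^2}{\mu_+^2}\Big(\delta^{-n}e^{-\delta N}+\delta^{-2}(N/\kappa)^{2\tau}\epsilon\Big)\Big).\tag{4.2}$$
The function $f_+$ is again real and invariant.

## 5 Iteration and convergence

By scaling assume $\mu=1$. Put $\vartheta=\beta/(4d^*+4)$ and $\tau_*=32\tau(n+2)/\vartheta$. For $m\ge0$ set
$$\epsilon_m=\epsilon^{(6/5)^m},\qquad\sigma_m=\tfrac\sigma2(1+2^{-m}),\qquad\delta_m=2^{-m-3}\sigma,$$
$$\mu_0=1,\qquad\mu_{m+1}=\epsilon_m^{1/4}\mu_m,\qquad\kappa_m=\epsilon_m^{1/(16\tau)},\qquad N_m=\kappa_m^{-\vartheta/(2n+4d^*+4)}.$$
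Then $(N_m/\kappa_m)^\tau\le\epsilon_m^{-1/8}$, and $\kappa_m\le\gamma/2$ if $\epsilon_*$ is small.

Start from $h_0=h$, $f_0=f$ and $\mathcal D_0=\mathcal D$. Suppose that $m$ steps have produced $h_m+f_m$, up to a constant, with $[f_m]_{\sigma_m,\mu_m,\mathcal D_m}\le\epsilon_m$. The total changes of $\omega$ and $j^{2\beta}Q_j$ are at most $C\epsilon\le C\epsilon_*\gamma$ in Lipschitz norm. So $h_m$ satisfies the size and Lipschitz bounds of Section 4, and its divisors with $|k|<K$ have modulus at least $\gamma/2$. Moreover,
$$|\omega_m(\rho)-\omega_m(\rho')|\ge\tfrac\gamma2|\rho-\rho'|,\qquad\|Q_{m,j}(\rho)-Q_{m,j}(\rho')\|\le\tfrac{K\gamma}8|\rho-\rho'|.\tag{5.1}$$

Let $\mathcal D_{m+1}$ be the closed subset of $\mathcal D_m$ on which all divisors with $K\le|k|\le N_m$ have modulus at least $\kappa_m$. There (4.1) holds. The KAM step gives a jet $S_m$ with time-one map $\Phi_m$, and by (4.2),
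$$[f_{m+1}]_{\sigma_{m+1},\mu_{m+1},\mathcal D_{m+1}}\le C4^m\epsilon_m^{5/4}\le\epsilon_{m+1}.$$
This closes the induction. Put $\mathcal D_*=\bigcap\mathcal D_m$.

Since $S_m$ is a jet, (3.1) gives $[S_m]_{\sigma_m,1}\le C\epsilon_m^{7/8}$. Therefore $\Phi_m$ maps $\mathcal O(\sigma_{m+1},\sigma_{m+1}/\sigma)$ into $\mathcal O(\sigma_m,\sigma_m/\sigma)$, and it is within $C4^m\epsilon_m^{7/8}$ of the identity in $C^1$.

It follows that $\Phi_0\circ\dots\circ\Phi_{m-1}$ converges in $C^1$ on $\mathcal O(\sigma/2,1/2)$. The limit $\Phi$ is symplectic and within $C\epsilon^{7/8}$ of the identity. The normal forms $h_m$ converge, and the coefficients of $f_m^T$ are $O(\epsilon_m)$. This proves part (2) of Theorem 2.1.

## 6 Measure estimate

Fix $m$ and use $\omega=\omega_m(\rho)$ as the parameter. By (5.1) and Weyl's inequality, each $\Lambda_\alpha$ has Lipschitz constant at most $K/4$ in $\omega$. A divisor with $|k|\ge K$ therefore increases at rate at least $\frac12$ in the direction of $k$. So the set of $\rho$ where its modulus is less than $\kappa_m$ has measure at most $C\gamma^{-n}\kappa_m$.

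Fix $k$ with $K\le|k|\le N_m$, and let $J_m=\kappa_m^{-1/(4d^*+4)}$. A divisor of modulus less than one either has block indices at most $CN_m$, or is of difference type with $|i-j|\le CN_m$.

If it is of difference type with $\min(i,j)>J_m$, and its modulus is less than $\kappa_m$, then
$$|\langle k,\omega\rangle+b_1(i-j)|\le\kappa_m+4MJ_m^{-\beta}\le C\kappa_m^\vartheta .$$
These are at most $CN_m$ conditions. The remaining divisors number at most $C(J_mN_m)^{2d^*+2}$. Summing over $k$,
$$\operatorname{meas}(\mathcal D_m\setminus\mathcal D_{m+1})\le C\gamma^{-n}N_m^{n+2d^*+2}\kappa_m^\vartheta=C\gamma^{-n}\epsilon_m^{(n+2)/\tau_*}.$$
Since $\epsilon\le\epsilon_*\gamma^{\tau_*}$, the sum over $m$ is at most $\epsilon^{1/\tau_*}$. Theorem 2.1 is proved. ∎

## 7 Linearization at the ground state

From now on $\beta=\frac1{12}$, $\|\cdot\|$ is the $L^2$ norm, and $\Pi_\nu$ is the spectral projection of $T$ on level $\nu$.

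### 7.1 Diagonalization

We recall some standard facts for $\varepsilon\ge0$; compare [14]. The positive minimizer exists by compactness and is unique by convexity in $|u|^2$. It is radially decreasing by rearrangement. The inequality $T\phi\le\lambda\phi$ gives a Gaussian bound, and elliptic regularity then makes $\phi$ a Schwartz function. Put
$$L_-=T+\varepsilon\phi^{2p}-\lambda,\qquad L_+=L_-+2p\varepsilon\phi^{2p},\qquad G(u)=\int\Big(\frac{|u|^{2p+2}}{p+1}-\phi^{2p}|u|^2\Big)dx .$$
Then
$$H(u)=\lambda\|u\|^2+(L_-u,u)+\varepsilon G(u),\qquad G\ge G(\phi).\tag{7.1}$$

Let $\mathsf P$ be the projection onto $X=\phi^\perp$, and $A_\pm=\mathsf PL_\pm|_X$. Both operators are positive definite. So the implicit function theorem continues $(\phi,\lambda)$ analytically in $\varepsilon$, with values in every $\mathcal H^s$. The continuation remains the lowest eigenfunction of $T+\varepsilon\phi^{2p}$, hence the minimizer when $\varepsilon\ge0$, by (7.1). This gives the branch on $\mathcal I$. We take $\varepsilon_0$ small, so that $A_\pm>0$ throughout.

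Following Bogoliubov's diagonalization, define
$$\Omega=(A_-^{1/2}A_+A_-^{1/2})^{1/2},\qquad R=A_-^{1/2}\Omega^{-1/2},\qquad R_\pm=\tfrac12(R\pm R^{*-1}).$$
The operators $A_\pm$ are isomorphisms $\mathcal H^{t+1}\cap X\to\mathcal H^t\cap X$ for $t\ge0$. By interpolation and duality, $A_-$ and $\Omega$ generate the same Hilbert scale. Hence $R$, $R^*$ and their inverses are bounded on each $\mathcal H^t\cap X$. The real-linear map
$$v=Bw:=R\,\Re w+\mathrm iR^{*-1}\Im w=R_+w+R_-\bar w$$
is symplectic and commutes with rotations. It satisfies
$$(A_+\Re v,\Re v)+(A_-\Im v,\Im v)=(\Omega w,w).\tag{7.2}$$

A *sector* consists of the products of one $Y$ with radial functions. In each sector, list the eigenvalues of $\Omega$ in increasing order, indexed by $q\ge0$, or by $q\ge1$ if $\ell=0$. This defines $\Omega_\alpha$, and normalized eigenfunctions $\chi_\alpha$ with real radial parts. Put
$$\Psi^\pm_\alpha=R_\pm\chi_\alpha,\qquad\Omega_0=0,\qquad\Lambda_\alpha=\lambda+\Omega_\alpha .$$
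We write $w=\sum w_\alpha\chi_\alpha$ and group the coordinates into blocks by level.

**Lemma 7.1.** *The following hold, with constants locally uniform in $\varepsilon\in\mathcal I$.*

*(a) $|\Omega_\alpha-2\nu_\alpha|\le C|\varepsilon|$. The functions $\Omega_\alpha$ are analytic, and the $\Psi_\alpha^\pm$ can be chosen analytic.*

*(b) If $w$ lies in level $\nu$, then $\|\langle x\rangle^{-1}R_\pm w\|\le C\nu^{-\beta}\|w\|$. The Hessian of $\|Bw\|^2-\|w\|^2$ has finite norm $|\cdot|_\beta$.*

*(c) For $\alpha\ne0$, $\Lambda_\alpha=2\nu_\alpha+d+O(\nu_\alpha^{-\beta})$.*

*(d) For $\alpha\ne0$, $\Omega_\alpha'(0)=-g_{00}(1-c_\alpha)$, where $c_\alpha=(p+1)g_{0\alpha}/g_{00}$. The numbers $c_\alpha$ are positive and rational, and tend to $0$ as $\nu_\alpha\to\infty$.*

*Proof.* (a) The operator $\Omega^2$ lies between $A_-^2$ and $A_-^2+C\varepsilon A_-$, and $\|L_--T+d\|\le C|\varepsilon|$. The min–max principle gives the bound. It also shows that the eigenvalues are simple in each sector when $|\varepsilon|$ is small.

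We prove simplicity for all $\varepsilon>0$. An eigenfunction $w$ gives $a=Rw$ and $b=R^{*-1}w$. After a multiple of $\phi$ is added to $b$, they satisfy
$$L_+a=\Omega_\alpha b,\qquad L_-b=\Omega_\alpha a .$$
The radial profiles are determined by the limit of $r^{-\ell}(a,b)$ at $r=0$. If the eigenvalue were multiple, we could make this limit $(1,-1)$.

Put $\xi_1=a/\phi$ and $\xi_2=-b/\phi$. The equations express each $(r^{d-1}\phi^2\xi_i')'$ as a combination of $\xi_1,\xi_2$ with nonnegative coefficients. Also $r^{d-1}\phi^2\xi_i'\to0$ as $r\to0$. So both $\xi_i$ increase and stay positive. Then $(L_-b,b)=\Omega_\alpha(a,b)<0$, a contradiction.

Identify $X$ with $\Psi_0^\perp$ by the rotation in the plane of $\phi$ and $\Psi_0$. Then
$$\mathcal B=\begin{pmatrix}0&-A_-\\A_+&0\end{pmatrix}$$
is a bounded analytic perturbation of a fixed operator with compact resolvent. Through $B$ it is similar to $w\mapsto\mathrm i\Omega w$. Its eigenvalues $\pm\mathrm i\Omega_\alpha$ are thus algebraically simple in each sector, and analytic perturbation theory applies.

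(b) The definitions give
$$L_-R_\pm w\mp R_\pm\Omega w=-p\varepsilon\,\mathsf P\phi^{2p}Rw.\tag{7.3}$$
Let $w$ be a unit vector in level $\nu$. By (a) and (7.3), $\|(T\mp2\nu)R_\pm w\|\le C$. In particular $\|R_-w\|\le C/\nu$. Lemma 11.1 and the Cauchy–Schwarz inequality give
$$\|\langle x\rangle^{-1}R_+w\|\le C\sum_i\langle i\rangle^{-\beta}\|\Pi_iR_+w\|\le C\Big(\sum_i\langle i\rangle^{-2\beta}\langle i-\nu\rangle^{-2}\Big)^{1/2}\le C\nu^{-\beta}.$$
The form $\|Bw\|^2-\|w\|^2$ is given by the symmetric operators $R^*R-1=2R^*R_-$ and $R^{-1}R^{*-1}-1=-2R^{-1}R_-$. Their $(i,j)$ blocks are $O(1/j)$, hence $O(1/\max(i,j))$ by symmetry.

(c) For $w=\chi_\alpha$, equation (7.3) reads
$$(T-\Lambda_\alpha)\Psi_\alpha^+=-\varepsilon\phi^{2p}\Psi_\alpha^+-p\varepsilon\,\mathsf P\phi^{2p}(\Psi_\alpha^++\Psi_\alpha^-).\tag{7.4}$$
The right side is $O(\nu_\alpha^{-\beta})$ by (b), and $\|\Psi^+_\alpha\|^2=1+\|\Psi_\alpha^-\|^2\ge1$. So $\Lambda_\alpha$ is within $C\nu_\alpha^{-\beta}$ of $d+2\mathbb Z$. For large $\nu_\alpha$, continuity from $\varepsilon=0$ identifies the nearest point as $2\nu_\alpha+d$.

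(d) Pairing (7.4) with $\Psi_\alpha$ gives $\Lambda_\alpha'(0)=(p+1)g_{0\alpha}$. Pairing the ground state equation with $\Psi_0$ gives $\lambda'(0)=g_{00}$. The Laguerre polynomials have rational coefficients, so evaluating the Gamma integrals gives $g_{0\alpha}\in\pi^{-dp/2}(p+1)^{-d/2}\mathbb Q$. Finally $g_{0\alpha}\to0$ by Lemma 11.1. ∎

### 7.2 The Thomas–Fermi limit

**Lemma 7.2.** *As $\varepsilon\to\infty$, we have $\lambda\to\infty$ and $\Omega_\alpha\to2\sqrt{\mathcal N_\alpha}$ for each $\alpha$.*

*Proof.* If $\lambda$ stayed bounded along a sequence, then $\int|x|^2\phi^2$ would be bounded and $\int\phi^{2p+2}$ would tend to $0$. This contradicts $\|\phi\|=1$.

**Step 1: the profile.** Put $\hbar=1/\lambda$, $\varsigma=\hbar^{2/3}$, $r=|y|$ and $\psi(y)=(\varepsilon\hbar)^{1/(2p)}\phi(y/\sqrt\hbar)$. Then
$$\hbar^2\Delta\psi=(r^2-1+\psi^{2p})\psi .$$
For $|y|\le2$ we apply the comparison principle on the ball of radius $\varsigma$ about $y$. As a subsolution take a multiple of the first Dirichlet eigenfunction of the ball. As a supersolution take
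$$\big((1-|y|^2)_++C\varsigma\big)^{1/(2p)}+(C\varsigma^5)^{1/(2p)}\big(\varsigma^2-|\cdot-y|^2\big)^{-1/p}.$$
Evaluating at the centre gives
$$\psi^{2p}\ge1-r^2-C\varsigma,\qquad\psi\le\big((1-r^2)_++C\varsigma\big)^{1/(2p)}+C\varsigma^{1/(2p)}.\tag{7.5}$$
Since $\psi$ decreases, $\varrho:=\psi^2$ converges uniformly to $\varrho_0=(1-r^2)_+^{1/p}$.

Where $|1-r|=O(\varsigma)$, (7.5) gives $|\Delta\psi|\le C\varsigma^{-2}\psi$. Harnack's inequality then extends the lower bound across this layer:
$$\varrho^p\ge c(1-r^2)_+.\tag{7.6}$$

**Step 2: the quadratic forms.** Fix a sector, with $Y$ real. The operators $L_-^{1/2}L_+L_-^{1/2}=0\oplus\Omega^2$ and $L_+^{1/2}L_-L_+^{1/2}$ have the same eigenvalues. So the $\Omega_\alpha^2$, $q\ge0$, are the min–max values of $(L_-b,b)/(L_+^{-1}b,b)$. With $b=\psi\xi$, this quotient is $\mathsf Q/\mathsf M$, where
$$\mathsf Q(\xi)=\int\varrho|\nabla\xi|^2,\qquad\mathsf M(\xi)=(\mathsf L^{-1}\psi\xi,\psi\xi),\qquad\mathsf L=-\hbar^2\Delta+r^2-1+(2p+1)\varrho^p .$$
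We have $\mathsf L\ge2p\varrho^p$ and $\mathsf L\ge r^2-1$. By (7.6) it follows that $\mathsf L\ge cV$, where $V=\varrho^p+|1-r^2|$. Hence, for every test function $\chi$,
$$2(\psi\xi,\chi)-(\mathsf L\chi,\chi)\le\mathsf M(\xi)\le\min\Big\{\frac1{2p}\int\varrho^{1-p}\xi^2,\ C\int\frac{\varrho\xi^2}V\Big\}.\tag{7.7}$$

The limit forms on the unit ball are $\mathsf Q_0=\int\varrho_0|\nabla\xi|^2$ and $\mathsf M_0=\frac1{2p}\int\varrho_0^{1-p}\xi^2$. They correspond to the operator
$$-2p(1-r^2)\Delta+4y\cdot\nabla .$$
This operator is triangular on the polynomials $r^{2q}Y$, with strictly increasing diagonal entries $4\mathcal N_\alpha$. Its polynomial eigenfunctions are complete in the sector for $\mathsf M_0$.

If $\mathsf Q_0(\xi)+\mathsf M_0(\xi)<\infty$, then $\varrho_0\xi\to0$ along a sequence $r\to1$. So we may integrate by parts against these polynomials. By Bessel's inequality, the min–max values of $\mathsf Q_0/\mathsf M_0$ over all such $\xi$ are the numbers $4\mathcal N_\alpha$.

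**Step 3: the upper bound.** Suppose that $\xi\to\xi_0$ in $L^2_{\rm loc}$ of the ball. The left side of (7.7), with $\chi$ supported in the ball, gives $\liminf\mathsf M(\xi)\ge\mathsf M_0(\xi_0)$. Test with the first $q+1$ eigenpolynomials, cut off outside $r\le2$. This yields $\limsup\Omega_\alpha^2\le4\mathcal N_\alpha$.

**Step 4: the lower bound.** Let $\xi$ be a combination, with fixed coefficients, of the first $q+1$ $\mathsf M$-orthonormal eigenfunctions, with $\mathsf M(\xi)=1$. Then $\mathsf Q(\xi)\le\Omega_\alpha^2\le C$, and (7.7) bounds a weighted mean of $\xi$. So $\xi$ is bounded in $H^1_{\rm loc}$ of the ball. Pass to a subsequence realizing $\liminf\Omega_\alpha^2$, along which every such $\xi$ converges in $L^2_{\rm loc}$ to some $\xi_0$. Then $\mathsf Q_0(\xi_0)\le\liminf\Omega_\alpha^2$.

We show that no part of $\mathsf M(\xi)$ is lost at the boundary. For $\frac12\le r\le2$, the radial profile satisfies
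$$\xi(r)^2\le C+C\int_{1/2}^r\varrho(t)^{-1}dt .$$
For $t\le r$ the ratio $\varrho(r)/\varrho(t)$ is at most one. If also $t<1$, then taking its square root and using (7.6) bounds it by $CV(r)^{1/(2p)}(1-t)^{-1/(2p)}$. Therefore $\varrho\xi^2\le CV^{1/(2p)}$ on $\frac12\le r\le2$, and
$$\int_{|r-1|<\delta}\varrho\xi^2/V\le C\delta^{1/(2p)},\qquad\int_{r<1}\varrho\xi^2\le C .$$
Next, $\int(r^2-1+\varrho^p)\varrho\xi^2\le\hbar^2\mathsf Q(\xi)$. Together with (7.5), this gives $\int_{r>1+\delta}\varrho\xi^2\le C\varsigma/\delta$.

Split $\xi$ at $r=1-\delta$. Apply the first upper bound in (7.7) to the inner part and the second to the outer part. Letting $\hbar\to0$ and then $\delta\to0$ gives $\mathsf M_0(\xi_0)\ge1$. Equality holds by Step 3.

The limits $\xi_0$ thus span a space of dimension $q+1$. The min–max principle gives $4\mathcal N_\alpha\le\liminf\Omega_\alpha^2$. ∎

## 8 Resonances

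Take $C_*>1$ so large that $c_\alpha<\frac14$ whenever $\mathcal N_\alpha\ge C_*$. Fix admissible sites and put $\mathbf m=(0,\ell_1,\dots,\ell_n)$. The sign $\equiv$ means equality for all $\varepsilon\in\mathcal I$.

**Lemma 8.1.** *Let $k\in\mathbb Z^{n+1}$ and $\alpha,\alpha'\ne0$.*

*(a) If $\langle k,\omega^0\rangle$ is constant in $\varepsilon$, then $k=0$.*

*(b) Suppose that $\langle k,\omega^0\rangle\equiv\Lambda_\alpha$ and $\langle k,\mathbf m\rangle=m_\alpha$, or that $\langle k,\omega^0\rangle\equiv\Lambda_\alpha+\Lambda_{\alpha'}$ and $\langle k,\mathbf m\rangle=m_\alpha+m_{\alpha'}$. Then $\alpha\in\{\alpha_1,\dots,\alpha_n\}$.*

*(c) Only finitely many triples $(k,\alpha,\alpha')$ with $k\ne0$ satisfy $\langle k,\omega^0\rangle\equiv\Lambda_\alpha-\Lambda_{\alpha'}$.*

*(d) $\Omega_b\pm\Omega_\alpha\pm\Omega_{\alpha'}\not\equiv0$ for $1\le b\le n$ and all signs.*

*Proof.* By Lemma 7.2, the total coefficient of $\lambda$ in any such identity is zero. What remains is an identity among the $\Omega$'s. We use its value at $0$, its derivative at $0$, and its limit at $\infty$. Recall that square roots of distinct squarefree integers are linearly independent over $\mathbb Q$.

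(a) The constant is an integer, by evaluation at $0$. So $2\sum_{b\ge1}k_b\sqrt{\mathcal N_b}\in\mathbb Z$, and (S1) gives $k_b=0$ for $b\ge1$. Then $k_0=0$ as well.

(b) Let $j\in\{1,2\}$ be the number of terms on the right. The limit at infinity shows that $k_b\ge0$ for $b\ge1$. It also shows that each $\mathcal N$ on the right has the same squarefree part as some $\mathcal N_b$. So all the factors $1-c$ in the derivative at $0$ lie in $(\frac34,1)$. Hence $\frac34j<\sum_{b\ge1}k_b<\frac43j$, that is, $\sum_{b\ge1}k_b=j$.

Put $\mathbf v_\alpha=\big(p(\ell_\alpha+\frac d2-1),\ \sqrt{2p\mathcal N_\alpha},\ \sqrt{1+p(d-2)}\big)$. Its components are nonnegative, and a direct calculation gives
$$|\mathbf v_\alpha|=1+p(\nu_\alpha+\tfrac d2-1).\tag{8.1}$$
In particular $\nu$ and $\mathcal N$ determine $\ell$. There are three cases.

- *$\Omega_b\equiv\Omega_\alpha$.* Then $\alpha$ and $\alpha_b$ have the same $\nu$ and $\mathcal N$, hence the same $(q,\ell)$.
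- *$\Omega_a+\Omega_b\equiv\Omega_\alpha+\Omega_{\alpha'}$ with $a\ne b$.* Up to order, $\mathcal N_\alpha=\mathcal N_a$ and $\mathcal N_{\alpha'}=\mathcal N_b$. By (S2) the levels agree too, hence so do the pairs $(q,\ell)$.
- *$2\Omega_b\equiv\Omega_\alpha+\Omega_{\alpha'}$.* The charges give $2\ell_b\le\ell_\alpha+\ell_{\alpha'}$. By (8.1), $|\mathbf v_\alpha|+|\mathbf v_{\alpha'}|=2|\mathbf v_b|\le|\mathbf v_\alpha+\mathbf v_{\alpha'}|$. So the two vectors are parallel. Their third components are equal and nonzero, so $\mathbf v_\alpha=\mathbf v_{\alpha'}=\mathbf v_b$.

In each case the charge condition now forces $m_\alpha=\ell_\alpha$. So $\alpha$ is one of the chosen sites.

(c) By the limit at infinity, at most two of $k_1,\dots,k_n$ are nonzero. By Lemma 7.1(a), $\langle k,\omega^0(\varepsilon)-\omega^0(0)\rangle$ is bounded on $[0,1]$, uniformly over all the triples.

The derivatives $\Omega_b'(0)$ are nonzero and have rational ratios. So a real linear relation between two of the functions $\Omega_b-\Omega_b(0)$ could be taken rational, which (a) excludes. Hence $k$ is bounded.

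For fixed $k$, evaluation at $0$ fixes $\nu_\alpha-\nu_{\alpha'}$. If there were infinitely many pairs, Lemma 7.1(c) would make $\langle k,\omega^0\rangle$ constant. This contradicts (a).

(d) In such an identity, the limit at infinity would force the three $\mathcal N$'s to have the same squarefree part. The three factors $1-c$ would then lie in $(\frac34,1)$. No signed sum of three such numbers vanishes. ∎

Consider all integer combinations of $1$ and finitely many $\Lambda_\alpha$ that do not vanish identically. Let $\mathcal E_0$ be the union of their zero sets. It is countable, by analyticity.

## 9 Normal form and twist

Fix $\varepsilon\in\mathcal I\setminus\mathcal E_0$. The modes other than $\alpha_0,\dots,\alpha_n$ are called *normal*.

### 9.1 Coordinates

Near the circle $\{e^{\mathrm i\theta_0}\phi\}$, write
$$u=e^{\mathrm i\theta_0}\big((1+\tilde y-\|v\|^2)^{1/2}\phi+v\big),\qquad v=Bw\in X .$$
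Then $\Im\int\bar u\,du=(1+\tilde y)\,d\theta_0+\Im\sum\bar w_\alpha\,dw_\alpha$, so $(\theta_0,\tilde y,w)$ are canonical. By (7.1) and (7.2), up to a constant,
$$H=\lambda\tilde y+\sum\Omega_\alpha|w_\alpha|^2+\varepsilon F,\qquad F=G(u)-G(\phi)-2p\int\phi^{2p}(\Re v)^2 .$$
Give $\tilde y$ weight two. Then $\varepsilon F=H_3+H_4+\cdots$, where $H_i$ has weight $i$.

Pass to the canonical variables $z=e^{\mathrm i\theta_0}w$ and $y=\tilde y-\|w\|^2$. The quadratic part becomes $\lambda y+\sum\Lambda_\alpha|z_\alpha|^2$.

We check that $F$, as a function of $(y,w)$ near zero, has bounded gradient in $Y_s$ and bounded Hessian in $|\cdot|_\beta$.

- The gradient of $G$ lies in $\mathcal H^s$, since this space is an algebra.
- The Hessian of $G$ consists of multiplications by functions in $\mathcal H^s$. These are $O(\langle x\rangle^{-2})$, because $s>1+d/4$. So Lemma 7.1(b) applies, as it does to the last term of $F$.
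- The square root depends on $w$ only through $\|Bw\|^2-\|w\|^2$, which is also covered by Lemma 7.1(b).
- The other terms from the chain rule are tensor products of vectors in $Y_s$.

Now substitute
$$y=\eta^2(\rho_0+r_0),\qquad z_{\alpha_b}=\eta\sqrt{\rho_b+r_b}\,e^{\mathrm i\theta_b}\quad(1\le b\le n).$$
Replace each normal $z_\alpha$ by $\eta z_\alpha$, and divide $H$ by $\eta^2$. The Hamiltonian is invariant for the charges $\mathbf m$, $m_\alpha$.

We remove the resonances of Lemma 8.1(c) by rotating coordinates, as in [7, 17]. Call two normal modes equivalent if $\Lambda_\alpha-\Lambda_{\alpha'}\equiv\langle k,\omega^0\rangle$ for some $k$. This $k$ is unique by Lemma 8.1(a). Choose a representative in each class, and let $k_\alpha$ be the vector relating $\alpha$ to it. Only finitely many $k_\alpha$ are nonzero. Make the symplectic substitution
$$z_\alpha\to e^{\mathrm i\langle k_\alpha,\theta\rangle}z_\alpha,\qquad r\to r-\sum k_\alpha|z_\alpha|^2 .$$
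It replaces $\Lambda_\alpha$ by $\tilde\Lambda_\alpha=\Lambda_\alpha-\langle k_\alpha,\omega^0\rangle$, and $m_\alpha$ by $m_\alpha-\langle k_\alpha,\mathbf m\rangle$. Equivalent modes now have equal frequencies.

Choose $\nu_*$ so large that:

- for $\nu_\alpha>\nu_*$, we have $k_\alpha=0$ and $|\Lambda_\alpha-2\nu_\alpha-d|<\frac12$;
- all other $\tilde\Lambda_\alpha$ are less than $2\nu_*+d+1$.

Group the normal modes above level $\nu_*$ into blocks by level. Group the finitely many others by the value of $\tilde\Lambda_\alpha$, and number these blocks first. This replaces our norms by equivalent ones. We obtain
$$H=h^0+\sum_{i\ge1}\eta^if_i,\qquad h^0=\langle\omega^0,r\rangle+\sum\tilde\Lambda_\alpha|z_\alpha|^2 .$$
For some $\mu_0>0$, the series converges in $[\cdot]_{1,\mu_0}$ for small complex $\eta$ and for $\rho$ in a complex neighbourhood of $\mathcal D$. Each $f_i$ is a trigonometric polynomial in $\theta$. By Lemma 7.1(c), $h^0$ satisfies the first bound of (A2) with $b_1=2$.

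**Lemma 9.1.** *For each $k$, the divisors of $h^0$ are bounded away from zero.*

*Proof.* For differences with $k=0$, this follows from the choice of blocks. No other divisor vanishes identically, by Lemma 8.1(a), (b) and the rotation. So none vanishes at $\varepsilon\notin\mathcal E_0$.

For fixed $k$, only divisors of difference type can accumulate, and only at points of $\langle k,\omega^0\rangle+2\mathbb Z$. For $k\ne0$ these points are nonzero, by Lemma 8.1(a). ∎

### 9.2 Normal form

We normalize the coefficients of $\eta,\eta^2,\dots$ in turn. At order $i$, let $f_i^{\le2}$ be the Taylor polynomial of degree two in $\zeta$ of the current coefficient. Treat $r$ and $\rho$ as parameters. Lemmas 4.1 and 9.1 give $S_i$, holomorphic in these parameters and with $[S_i]^+<\infty$, such that
$$\{h^0,S_i\}+f_i^{\le2}=\hat h_i=Z_i(\rho+r)+\sum_j\langle Q^{(i)}_j(\rho+r)z_j,\bar z_j\rangle .$$
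Apply the time-one map of $\eta^iS_i$. By Lemma 3.2, the new Hamiltonian has an expansion of the same kind on a smaller domain, independent of $\eta$. Lower coefficients are unchanged, and the coefficient of $\eta^i$ becomes $\hat h_i+O(\zeta^3)$.

We claim that $\hat h_1=0$. The function $f_1$ is $H_3$ in the new variables. A monomial of $H_3$ contributes to $f_1^{\le2}$ only if it is $\tilde yw_\alpha$, $\tilde y\bar w_\alpha$, or a cubic monomial with a tangential factor. Each of these is an eigenfunction of $\{\cdot,h^0\}$. The eigenvalue is nonzero, by $\Omega_\alpha>0$ and Lemma 8.1(d).

A term of $\hat h_1$ either commutes with $h^0$, or is a $\theta$-independent multiple of $z_\alpha\bar z_{\alpha'}$ with $\nu_\alpha=\nu_{\alpha'}>\nu_*$. The first kind has just been excluded. In $f_1$, the products of the second kind always carry a factor $e^{\pm\mathrm i(\theta_b-\theta_0)}$. This proves the claim. It also shows that, up to $O(\zeta^3)$, $S_1$ is obtained by dividing each of these monomials by its eigenvalue.

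Consequently $Z:=Z_2$ is the average of $f_2+\frac12\{f_1,S_1\}$ at $\zeta=0$. To compute it, consider the torus
$$w=\sum_{b=1}^n\sqrt{I_b}\,e^{\mathrm i\varphi_b}\chi_b,\qquad\tilde y=\sum_{b=0}^nI_b,$$
and let $[\![\cdot]\!]$ be the average over $\varphi$. On this torus write $\partial H_3/\partial\bar w_\alpha=\sum_kF_{k\alpha}e^{\mathrm i\langle k,\varphi\rangle}$. Only $k=0$ and $k=\pm e_a\pm e_b\in\mathbb Z^n$ occur. Put $\varpi_k=\sum k_b\Omega_b$. The $w_\alpha$ component of $X_{S_1}$ has Fourier coefficients $F_{k\alpha}/(\varpi_k-\Omega_\alpha)$. Hence
$$Z(I)=[\![H_4]\!]+\sum_{k}\sum_{\alpha\ne0}\frac{|F_{k\alpha}|^2}{\varpi_k-\Omega_\alpha}.\tag{9.1}$$
This is a quadratic form in $I=(I_0,\dots,I_n)$.

**Lemma 9.2.** *If $C_*$ is large, then $Z$ is nondegenerate for all but countably many $\varepsilon$.*

*Proof.* We first show that the coefficients of $Z$ are meromorphic near $\mathcal I$. Identify $X$ with $\Psi_0^\perp$ as in Lemma 7.1. As functions of $(\tilde y,v)$, the terms $H_3,H_4$ are analytic in $\varepsilon$. So is the torus $v_1=Bw$. The sum in (9.1) equals $\frac12[\![d_vH_3(v_1)v_2]\!]$, where
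$$\Big(\sum_b\Omega_b\partial_{\varphi_b}-\mathcal B\Big)v_2=\mathrm i\,\partial_{\bar v}H_3(v_1).$$
Solving this involves finitely many resolvents $(\mathrm i\varpi_k-\mathcal B)^{-1}$. They exist off $\mathcal E_0$, so they are meromorphic by the analytic Fredholm theorem.

It now suffices to show that $Z^0=\lim_{\varepsilon\to0}Z/\varepsilon$ is nondegenerate. In the rest of this proof, $C$ depends only on $d$ and $p$.

*The quartic term.* Its contribution to $Z^0$ is the quadratic part in $I$ of
$$\frac1{p+1}\Big[\!\!\Big[\int\Big|\sqrt{1+I_0}\,\Psi_0+\sum_{b\ge1}\sqrt{I_b}\,e^{\mathrm i\varphi_b}\Psi_b\Big|^{2p+2}\Big]\!\!\Big].$$
The coefficient of $I_0^2$ is $\frac p2g_{00}$. That of $I_b^2$, $b\ge1$, is $\frac14p^2(p+1)g_{bb}$. That of $I_aI_b$, $a\ne b$, is at most $Cg_{ab}$ in modulus.

*The cubic terms.* We have $\sum|F_{k\alpha}|^2=O(\varepsilon^2)$. By Lemma 7.1(a), only the terms whose denominator vanishes at $\varepsilon=0$ contribute to $Z^0$. These have $k=e_a\pm e_b$ and $\nu_\alpha=\nu_a\pm\nu_b\ge C_*$, by (S3). Since $\mathcal N_\alpha\ge\nu_\alpha$, Lemma 7.1(d) shows that their denominators have derivative at least $g_{00}/2$ in modulus at $0$.

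At $\varepsilon=0$,
$$H_3/\varepsilon=\int\Psi_0^{2p-1}P_3(v,\bar v)+2p\,(\tilde y-\|v\|^2)\int\Psi_0^{2p+1}\Re v,$$
where $P_3$ is a cubic form depending only on $p$. On the torus, the $k$-th Fourier coefficient of the gradient of the second term is a combination of $\Psi_a$ and $\Psi_b$ if $k=e_a+e_b$. It is a multiple of $\Psi_a$ if $k=e_a-e_b$. In both cases it is orthogonal to level $\nu_a\pm\nu_b$.

The first term gives a constant multiple of $\sqrt{I_aI_b}\,\Psi_0^{2p-1}\Psi_a\Psi_b$, with $\Psi_b$ conjugated for the minus sign. By the adjoint of Lemma 11.1, its projection on that level has squared norm at most $CC_*^{-2\beta}g_{ab}I_aI_b$.

So for large $C_*$, the matrix of $Z^0$ has diagonal entries at least $g_{bb}/4$. Its other entries are at most $Cg_{ab}$ in modulus. Divide row and column $b$ by $\sqrt{g_{bb}}$. By (S3) the resulting matrix is strictly diagonally dominant. ∎

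### 9.3 Proof of Theorem 2.2(2)

Let $\mathcal E$ be the union of $\mathcal E_0$ and the exceptional sets of Lemma 9.2 for all admissible tuples. Choose an integer $P'>(P+6)\tau_*$, and normalize all orders below $3P'$. On a domain $\mathcal O(\sigma,\mu_1)$ independent of $\eta$, we obtain
$$H=\mathrm{const}+h+f'+f'',\qquad(f')^T=0,\quad[f']\le C,\quad[f'']\le C\eta^{3P'}.$$
Here $h$ is a normal form with
$$\omega(\rho)=\omega^0+\eta^2\nabla Z(\rho)+O(\eta^3).$$
Its blocks differ from those of $h^0$ by $O(\eta^2j^{-2\beta})$. All these bounds hold in Lipschitz norm, by Cauchy's estimates in $\rho$.

By Lemma 9.2, (A1) holds with $\gamma=c\eta^2$. Then (A2) holds with $K$ independent of $\eta$. For small $\eta$, (A3) follows from Lemma 9.1. Take $\mu=\eta^{P'}$. By (3.1),
$$[f'+f'']_{\sigma,\mu,\mathcal D}\le C\eta^{P'}\le\epsilon_*\gamma^{\tau_*}.$$

Theorem 2.1, with $n+1$ angles, gives linearly stable tori outside a set of measure at most $C\eta^{P'/\tau_*}\le\eta^P$. The map $\rho\mapsto\omega_*$ is bi-Lipschitz, so removing a null set makes $\omega_*$ Diophantine. The normalizing maps move the scaled variables by $O(\eta)$, which gives the expansion of $U$. ∎

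## 10 Density of admissible sites

We prove Theorem 2.2(1). To a mode attach the positive integers $A=1+p(\nu-\ell)$ and $A'=1+p(\nu+\ell+d-2)$. Then
$$AA'=2p\mathcal N+1+p(d-2),\qquad A+A'=2p\nu+2+p(d-2).$$
By the divisor bound, a given value $\mathcal N\le CL^2$ is taken by $L^{o(1)}$ pairs $(q,\ell)$.

**(S1).** At most $CL$ integers below $CL^2$ have a given squarefree part. So each squarefree part occurs for at most $L^{1+o(1)}$ of the $L^2$ sites. Hence (S1) fails for a vanishing proportion of tuples.

**(S2).** Fix $\alpha_b$. The difference $D=\nu_b-\nu_{\alpha'}$ has $L^{o(1)}$ possible values, all $O(L^2)$. Fix one with $D\ne0$. Let $A,A'$ belong to $\alpha_a$, and let $\tilde A,\tilde A'$ belong to $\alpha$. If $\mathcal N_\alpha=\mathcal N_a$ and $\nu_\alpha-\nu_a=D$, then
$$(\tilde A-A)(\tilde A'-A)=-2pDA .$$
There are $L$ values of $A$. Each leaves $L^{o(1)}$ choices of $(\tilde A,\tilde A')$, and these determine $A'$. So at most $L^{1+o(1)}$ sites $\alpha_a$ are excluded.

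**(S3).** The condition on levels excludes a proportion $O(1/L)$. Let $\mathsf f_\alpha(r)$ be the radial factor of $r^{(d-1)/4}e^{-(p-1)r^2/4}\Psi_\alpha$, normalized in $L^4(dr)$. The Cauchy–Schwarz inequality on the sphere gives
$$g_{ab}/\sqrt{g_{aa}g_{bb}}\le\int_0^\infty\mathsf f_a^2\mathsf f_b^2\,dr.\tag{10.1}$$

Write $(q_b,\ell_b)=\lfloor Lx_b\rfloor$ with $x_b\in(0,1)^2$, and use the variable $t=r/\sqrt L$. By Lemma 11.2, the probability measure $\mathsf f_b^4\,dr$ concentrates on a finite set $\Sigma(x_b)\subset(0,\infty)$. The measure $\mathsf f_0^4\,dr$ concentrates at $t=0$.

For fixed $t$, the condition $t\in\Sigma(x)$ confines $x$ to a curve. So these sets are pairwise disjoint for almost every $(x_1,\dots,x_n)$. For such points, the right side of (10.1) tends to $0$ by the Cauchy–Schwarz inequality. Dominated convergence finishes the proof. ∎

## 11 Appendix

**Lemma 11.1.** $\|\langle x\rangle^{-1}\Pi_\nu\|_{L^2\to L^2}\le C\langle\nu\rangle^{-1/12}$.

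*Proof.* The normalized one-dimensional Hermite functions satisfy $\|\mathsf h_m\|_\infty\le C\langle m\rangle^{-1/12}$; see [19, §1.5]. Expand $u=\Pi_\nu u$ in their tensor products. Split it orthogonally as $u_1+\dots+u_d$, where all products in $u_i$ have $i$-th index at least $\nu/d$.

Two different multi-indices of length $\nu$ differ in some coordinate other than the $i$-th. So integration in the other variables removes all cross terms, and
$$\int\langle x_i\rangle^{-2}|u_i|^2dx\le\pi\sup_{m\ge\nu/d}\|\mathsf h_m\|_\infty^2\,\|u_i\|^2 .$$
Summing over $i$ proves the lemma. ∎

**Lemma 11.2.** *Let $(q,\ell)/L\to x=(\bar q,\bar\ell)\in(0,\infty)^2$. Put*
$$W(t)=4\bar q+2\bar\ell-t^2-\bar\ell^2/t^2,\qquad b(t)=(p-1)t/2 .$$
*In the variable $t=r/\sqrt L$, the measures $\mathsf f_\alpha^4\,dr$ concentrate on the set $\Sigma(x)=\{t>0:W+b^2=0\}$, which has at most two points.*

*Proof.* Let $\mathsf f(t)$ be the rescaled function, normalized in $L^4(dt)$. Put $\mathsf y=t^{(d-1)/4}e^{(p-1)Lt^2/4}\mathsf f$. The radial equation gives
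$$L^{-2}\mathsf y''+W_L\mathsf y=0,\qquad(L^{-1}\partial_t+b_L)^2\mathsf f+W_L\mathsf f=0,$$
where
$$W_L=\frac{2\nu+d}L-t^2-\frac{(\ell+d/2-1)^2-1/4}{L^2t^2}\to W,\qquad b_L=b+\frac{d-1}{4Lt}\to b .$$

*No mass escapes to $0$ or $\infty$.* The function $\mathsf y^2$ is convex where $W_L<0$, and it vanishes at both ends. So its $q$ positive zeros $t_i$ lie in a fixed compact subset of $(0,\infty)$. We have
$$\frac{\mathsf f'}{\mathsf f}=\frac{\ell+(d-1)/4}t-\frac{p+1}2Lt+\sum_{i=1}^q\frac{2t}{t^2-t_i^2}.$$
This is at least $L$ for small $t$ and at most $-L$ for large $t$, uniformly in $L$. Hence the mass outside a fixed compact interval tends to $0$.

*Elliptic points.* Let $t_0\notin\Sigma(x)$. Unless $p=1$ and $W(t_0)>0$, the symbol $(\mathrm i\xi+b(t_0))^2+W(t_0)$ has no real zero. Let $P_0$ be the operator with coefficients frozen at $t_0$. Its inverse is convolution with an exponentially decaying kernel, so
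$$\|g\|_4+\|g'/L\|_4\le C\|P_0g\|_4 .$$
Apply this to $\mathsf f$ times a cutoff with small support around $t_0$. The variation of the coefficients is absorbed by the left side. The commutator is $O(1/L)$, because the equation bounds $\mathsf f'/L$ locally in $L^4$. So the mass near $t_0$ tends to $0$.

*The interval $W>0$ when $p=1$.* The Liouville–Green approximation [16, Chapter 6] gives constants $a_L,\varphi_L$ such that
$$\mathsf y=a_LW^{-1/4}\Big(\cos\Big(L\int\sqrt{W_L}+\varphi_L\Big)+o(1)\Big),$$
uniformly on each compact subinterval $E$. Thus
$$\int_E\mathsf y^4=a_L^4\Big(\tfrac38\int_EW^{-1}+o(1)\Big).$$
The left side is bounded independently of $E$ and $L$. But $W^{-1}$ is not integrable at the endpoints of the interval. Therefore $a_L\to0$, and the mass on each $E$ tends to $0$. ∎
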